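\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\sym}{\mathrm{sym}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\step}[2]{\smallskip\noindent{\bf #1. (#2)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Isometric embeddings in half the Janet dimension]{Isometric embeddings with $L^p$ second fundamental form exist in half the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

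\begin{abstract}
We prove that, for every finite $p$, each closed smooth Riemannian manifold of dimension $d$ has an isometric embedding of class $W^{2,p}$ into a Euclidean space of dimension $d^2/4+O(p^2d)$. Such embeddings approximate every strictly short map. For large $d$ this is about half of the Janet dimension, below which a generic metric has no smooth isometric immersion, even locally. The Gauss equation prevents going below $0.211\,d^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the number of dimensions needed to realize a Riemannian metric by a submanifold that has a second fundamental form. Let $(X,g)$ be a smooth Riemannian manifold of dimension $d\ge2$. Its isometric immersions in codimension $k$ are the solutions of:
\begin{equation}\label{II}
u^*e\doteq(\nabla u)^T\nabla u=g,\qquad\mbox{for }\;u:X\to\R^{d+k}.
\end{equation}
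The number of equations in (\ref{II}) is the \emph{Janet dimension} $d_*=d(d+1)/2$. For a generic $g$ there are no smooth solutions, even locally, when $d+k<d_*$ \cite{GR}. Solutions of class $\C^1$ exist locally already for $k=1$ \cite{Nash1,Kui}. Between these regimes lie the solutions $u\in W^{2,2}$. They have a second fundamental form $B$, which satisfies almost everywhere the Gauss equation:
\begin{equation}\label{Gauss}
\langle B_{is},B_{jt}\rangle-\langle B_{it},B_{js}\rangle=R_{ijst}.
\end{equation}
This forces $k$ to grow quadratically in $d$, but with a smaller coefficient than in $d_*$. The parameter count that leads to $d_*$ involves derivatives of $u$ of high order. One may therefore ask whether the Janet dimension is needed when only two derivatives are required. We refer to \cite{GR,Gro1,Gro2} for the problem of the least dimension at a given smoothness. We show that in the Sobolev classes the answer is negative.

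\subsection{The main results}

\begin{theorem}\label{th_final}
Let $p\in[2,\infty)$, and let:
$$k\ge\frac{d^2}{4}+C_0\,p^2d,\qquad\mbox{where }\;C_0=5\cdot10^4.$$
Let $(X,g)$ be a closed smooth Riemannian manifold of dimension $d$, and let $\underline u\in\C^1(X,\R^{d+k})$ satisfy $\underline u^*e<g$. Then, for every $\alpha\in(0,1)$ and $\epsilon>0$, there is an embedding $u\in W^{2,p}\cap\,\C^{1,\alpha}(X,\R^{d+k})$ such that:
$$\|u-\underline u\|_0\le\epsilon,\qquad u^*e=g.$$
\end{theorem}

\noindent Constant maps are strictly short, so the theorem includes an existence statement. Together with the classical parameter count in (\ref{Gauss}), it gives:

\begin{corollary}\label{th_dim}
Let $q_p(d)$ be the least $q$ such that every closed smooth Riemannian $d$-manifold has a $W^{2,p}$ isometric embedding into $\R^q$. For every $p\in[2,\infty)$:
$$0.211<\frac{3-\sqrt3}{6}\le\liminf_{d\to\infty}\frac{q_p(d)}{d^2}\le\limsup_{d\to\infty}\frac{q_p(d)}{d^2}\le\frac14.$$
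The same bounds hold for local isometric immersions of smooth metrics.
\end{corollary}

\noindent We have not optimized $C_0$, and the dimension drops below $d_*$ only when $d$ is large in terms of $p$. We do not reach the classes $\C^{1,1}$ or $\C^2$. We also do not close the gap in Corollary \ref{th_dim}; the coefficient $1/4$ comes only from the algebraic Lemma \ref{lem_alg}.

\subsection{Comparison with the literature}
Analytic metrics have local isometric embeddings into $\R^{d_*}$ by Janet \cite{Jan} and Cartan \cite{Car}. Long \cite{Lon} recently obtained the same for smooth metrics with $d=4$. Global smooth embeddings are due to Nash \cite{Nash2}, and the target dimension was lowered to $d_*+O(d)$ by Gromov \cite{Gro1} and G\"unther \cite{Gun}. The algebra of (\ref{Gauss}) was studied in \cite{BBG}. To our knowledge, no construction for general metrics below the Janet dimension was available even in $W^{2,2}$.

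Convex integration produces solutions of class $\C^{1,\alpha}$. It reaches $\alpha<1/(2d-1)$ in codimension one \cite{In}, improving on \cite{CDS,CHI}, and $\alpha<1/(1+2d_*/k)$ in codimension $k$ \cite{LL}; see also \cite{CS2}. \emph{Full flexibility}, meaning all $\alpha<1$, was proved by K\"all\'en \cite{Kal} in high codimension. Inauen and Lewicka \cite{IL} proved it for the Monge-Amp\`ere system with $d=k=2$, and Lewicka \cite{Lew} for (\ref{II}) in the same dimensions. Cao, Hirsch, Inauen and Lewicka \cite{CHIL} extended it to local immersions into $\R^{d_*+1}$, and to closed manifolds in codimension $(d+1)d_*-d+1$. None of these results controls second derivatives.

\subsection{Overview of the main estimates}
We write $Q(v)=(\nabla v)^T\nabla v$. A small perturbation of an immersion, with normal part $V$ and tangential part $W$, changes the metric to leading order by the von K\'arm\'an expression $Q(v+V)-Q(v)+2\,\sym\nabla W$, where $v$ describes the immersion as a graph. A general transfer principle of this kind is given in \cite{IL2}.

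Theorem \ref{th_final} results from alternating two ``stage'' constructions. The first one is a $d$-dimensional counterpart of \cite[Theorem 1.3]{IL}.

\begin{theorem}\label{thm_stage}
Let $k\ge d$ and $C_a\ge1$, and let $N\ge2d_*(d_*+1)$ be an integer. For every sufficiently large integer $\sigma$ there is a field $\mathcal R\in\C_c^\infty(B_2,\R^{d\times d}_{\rm sym})$, with $\|\mathcal R\|_4\le\sigma^{-1/2}$, such that the following holds. Let $\M\ge1$, $v\in\C^\infty(\bar B_3,\R^k)$ and $a\in\C_c^\infty(B_1)$ satisfy $\|v\|_2\le\M$ and $\|a\|_4\le C_a$. Then there are $V\in\C^\infty_c(B_2,\R^k)$ and $W\in\C_c^\infty(B_2,\R^d)$ with:
\begin{align*}
&\|V\|_2\le\M\sigma^{(d_*+2)N},\qquad\|W\|_2\le\M^2\sigma^{2(d_*+2)N},\\
&\|Q(v+V)-Q(v)+2\,\sym\nabla W-a^2e_1\otimes e_1-\mathcal R\|_0\le\sigma^{-N^2}.
\end{align*}
\end{theorem}

\noindent The quotient of the blow-up rate and the decay rate is $(d_*+2)/N$, which is as small as we please. The second stage solves (\ref{II}) exactly, on most of a domain.

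\begin{theorem}\label{thm_exact}
Let $J\ge1$ be an integer and $k\ge d^2/4+3d+4dJ(2J+1)$. There is $C_*\ge1$, depending only on $d,k$, with the following property. Fix constants $\{C_j\}_{j\ge0}$, a sufficiently large integer $1/\theta$, and $L\ge1/\theta$. Let $\beta>0$ be sufficiently small in terms of these. Let $\omega\subset B_L$ be open. Let $u$ be a smooth map of $\bar B_{2L}$ into $\R^{d+k}$, and $g$ a smooth matrix field with $|g-\Id|\le1/2$, such that for all $j\ge0$:
\begin{equation}\label{Assu}
\|\nabla^{j+2}u\|_0\le C_j\theta^{60}\beta,\qquad\|\nabla^j(g-Q(u)-\beta^2\Id)\|_0\le C_j\theta^{60}\beta^2.
\end{equation}
Then there are a compact set $F\subset\omega$ with $\dist(F,\partial\omega)\ge1/\theta$, and $\tilde u\in\C^{1,1}$ equal to $u$ outside a compact subset of $\omega$, which satisfy:
\begin{align*}
&\|\tilde u-u\|_{1,1}\le C_*\beta,\\
&C_*^{-1}\beta^2\varrho^2\,\Id\le g-Q(\tilde u)\le C_*\beta^2\varrho^2\,\Id,\qquad\mbox{where }\;\varrho=\min\{1,\dist(\cdot,F)\},\\
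&|\omega\setminus F|\le C\theta^JL^d+|\{x\in\omega:\ \dist(x,\partial\omega)\le3/\theta\}|.
\end{align*}
The constant $C$ does not depend on $\theta,L,\beta$.
\end{theorem}

\noindent Thus the Hessian grows by about $\theta^{-60}$, while the unsolved set shrinks by about $\theta^J$. Taking $J$ proportional to $p$ will make the iteration converge in $W^{2,p}$.

\subsection{Overview of the strategy of proofs}
We start from the idea of Inauen and Lewicka \cite{IL}, who assign each of two codimensions to one coordinate direction. The Hessian of a component of $v$ is then \emph{unbalanced}, being large only in its own direction. A later corrugation interacts only with the small entries, so that its error is quadratic in the ratio of frequencies. The construction can thus be repeated many times within one stage, while the main increase of the Hessian is paid only once.

In Theorem \ref{thm_stage} we make this assignment local. Each corrugation is concentrated near a periodic family of parallel hyperplanes, which we call a \emph{wall}. Its large second derivatives are further confined to thin slabs at all later scales. The walls are in general position, so at most $d$ of them meet. A new corrugation can therefore always find a codimension in which only small entries are present, and these we remove by flattening. Errors are estimated through integration by parts, as in \cite{CHI,IL}. The concentration on walls is reminiscent of Regge calculus \cite{Reg}.

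This stage cannot by itself bound the second derivatives, because the curvature of the defect does not tend to zero. In Theorem \ref{thm_exact} we use the assignment of directions to codimensions in a second way. About $d^2/4$ corrugations, each with its own direction and codimension, create a flat background at which the linearization of (\ref{Gauss}) is surjective. On small cubes the defect can then be removed, to third order, by polynomials. Gluing these polynomials leaves errors on thin walls.

In finitely many initial rounds we cancel the wall errors by Nash spirals in separate codimensions, as in \cite{Kal}, except where more than $J$ walls meet. After that, the curvature of the defect is so small that the walls can simply be discarded, as in Alberti's Lusin-type theorem \cite{Alb}. On the discarded set we start again. There we use Theorem \ref{thm_stage} to pass to a much finer scale at negligible cost, with bounds adapted to the distance from the solved set, in the spirit of \cite{CS1}.

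\subsection{Organization of the paper and notation}
Section \ref{sec_prep} contains the preparatory lemmas. Section \ref{sec_step} constructs one ``step'', which is iterated in section \ref{sec_stage} to prove Theorem \ref{thm_stage}. Theorem \ref{thm_exact} is proved in section \ref{sec_exact}, and the main results in section \ref{sec_NK}.

\medskip

\noindent By $\|\cdot\|_j$ and $\|\cdot\|_{j,\alpha}$ we denote the $\C^j$ and $\C^{j,\alpha}$ norms. Further, $B_r=B(0,r)$, and $P^t$ is the open $t$-neighbourhood of a set $P$. We fix a standard radial mollifier $\varphi$, and put $\varphi_l=l^{-d}\varphi(\cdot/l)$. For matrix fields, $E\equiv E'$ means that $E-E'=\sym\nabla W$ with $W$ smooth and compactly supported. Statements about supports then refer to $W$ as well. Constants $C$ may change from line to line.

We use Whitney covers \cite[Chapter VI]{Ste}. Let $\rho\ge0$ be $1/100$-Lipschitz, on $\R^d$, or on $X$ with $\rho$ small. The \emph{cover at scale $\rho$} is a locally finite cover of $\{\rho>0\}$ by balls $\mathbb B_i=B(x_i,\rho(x_i))$, such that the balls $3\mathbb B_i$ split into boundedly many disjoint families. It comes with $\psi_i\in\C_c^\infty(\mathbb B_i)$ satisfying $\sum\psi_i^2=1$ and $|\nabla^j\psi_i|\le C\rho^{-j}$. If $\rho$ is $1$-Lipschitz, we use the cover at scale $\rho/100$ to regularize a Lipschitz function $f$ by $f^\flat=\sum\psi_i^2f(x_i)$. Then $\rho/2\le\rho^\flat\le2\rho$, and:
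\begin{equation}\label{flat}
|f^\flat-f|\le C\,\mathrm{Lip}(f)\rho,\qquad|\nabla^jf^\flat|\le C\,\mathrm{Lip}(f)\rho^{1-j}\quad\mbox{for }\;j\ge1.
\end{equation}

\section{Five preparatory statements}\label{sec_prep}

The first lemma is an integration by parts for functions of which only two derivatives are controlled.

\begin{lemma}\label{lem_IBP}
Let $\phi,\psi\in\C_c^\infty(B(x_0,R/\mu))$ have Hessians bounded by $m$, and let $\bar\mu\ge\mu$. Then $\sym(\nabla\phi\otimes\nabla\psi)\equiv E+E^*$, with supports in $B(x_0,(R+1)/\mu)$, where:
$$\mu^2\|E\|_0+\bar\mu^2\|E^*\|_0\le Cm^2,\qquad\|\nabla^2E\|_0\le Cm^2\big(1+\log(\bar\mu/\mu)\big).$$
The constant $C$ depends only on $d,R$.
\end{lemma}
\begin{proof}
By polarization, let $\psi=\phi$. Put $\phi_l=\phi*\varphi_l$. The kernel $\partial_l\varphi_l$ annihilates affine functions, so $\|\nabla^j\partial_l\phi_l\|_0\le Cml^{1-j}$ and $\|\nabla^{j+2}\phi_l\|_0\le Cml^{-j}$. Integrating the identity:
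$$\partial_l(\nabla\phi_l\otimes\nabla\phi_l)=2\,\sym\nabla(\partial_l\phi_l\nabla\phi_l)-2\,\partial_l\phi_l\nabla^2\phi_l$$
over $l\in(0,1/\mu)$, we obtain the claim with:
$$E=\nabla\phi_{1/\mu}\otimes\nabla\phi_{1/\mu}+2\int_{1/\bar\mu}^{1/\mu}\partial_l\phi_l\nabla^2\phi_l\,\mathrm dl,\qquad E^*=2\int_0^{1/\bar\mu}\partial_l\phi_l\nabla^2\phi_l\,\mathrm dl.\qedhere$$
\end{proof}

\noindent We now describe the walls. List the vectors $e_i$ and $e_i+e_j$, $i<j$, as $\eta_1=e_1,\ldots,\eta_{d_*}$, and extend the list periodically. Any $d_*$ consecutive matrices $\eta_n\otimes\eta_n$ form a basis of $\R^{d\times d}_{\rm sym}$, whose coordinate functionals we denote by $L_n$. Fix an integer $K$, and define the sets of \emph{labels}:
$$\OO_n=\{n\}\cup\{(n,s,i):\ 0\le s<d,\ 1\le i\le d\},\qquad\OO=\bigcup_{n=1}^K\OO_n.$$
Put $\eta_{(n,s,i)}=e_i$. Choose numbers $\{c_o\}_{o\in\OO}$ which, together with $1$, are linearly independent over $\mathbb Q$, and set:
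$$h_o(y)=\dist(\langle\eta_o,y\rangle-c_o,\Z).$$

\begin{lemma}\label{lem_cover}
There is $\epsilon\in(0,1/2)$, depending only on $d,K$, such that each set $\{h_n=0\}$, $n\le K$, is the union of a family $\mathcal P_n$ of compact convex \emph{pieces} of diameter at most $\sqrt d$. Each piece $P$ carries a set $I(P)\subset\OO\setminus\{n\}$, whose cardinality $|I(P)|\le d-1$ is called its \emph{type}. Moreover:
\begin{itemize}
\item[(i)] distinct pieces of the same type are at distance at least $15\epsilon$,
\item[(ii)] if $o\notin I(P)$ and $o\ne n$, then $h_o>\epsilon$ on $P^{6\epsilon}$.
\end{itemize}
\end{lemma}
\begin{proof}
Any $d+1$ of the vectors $\eta_o$ satisfy a nontrivial integer relation, so the corresponding $h_o$ have no common zero. By periodicity, there is $t\in(0,\frac1{4d})$ such that at each point at most $d$ of the $h_o$ are $\le dt$. For $I\subset\OO\setminus\{n\}$ of cardinality $s\le d-1$, put:
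$$F_I=\{h_n=0,\quad h_o\le st\ \mbox{ for }o\in I,\quad h_o\ge(s+1)t\ \mbox{ for }o\notin I\cup\{n\}\}.$$
These sets cover $\{h_n=0\}$. Indeed, at a given point list the other values increasingly as $h_{(1)},h_{(2)},\ldots$, and put $h_{(0)}=0$. Since $h_{(d)}>dt$, the largest $s\le d-1$ with $h_{(s)}\le st$ has $h_{(s+1)}>(s+1)t$.

Each condition defining $F_I$ confines $\langle\eta_o,y\rangle$ to a union of closed intervals shorter than $1$, separated by gaps of length at least $2t$. Choosing one interval for each $o$ defines a piece $P$, with $I(P)=I$. It lies in a unit cube, because all coordinate directions occur among the $\eta_o$. If $|I|=|I'|$ and $o\in I\setminus I'$, the values of $h_o$ on $F_I$ and $F_{I'}$ differ by at least $t$. As $|\eta_o|\le2$, both claims hold with $\epsilon=t/30$.
\end{proof}

\noindent The next lemma selects the codimension to be used on each piece.

\begin{lemma}\label{lem_vec}
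Let $k\ge d$. For each $P$ in a finite subfamily of $\mathcal P_n$, let $E_P\subset\R^k$ be a subspace of dimension at most $|I(P)|$. Then there are unit vectors $\nu_P\perp E_P$ such that, for every $y$, the Gram matrix of $\{\nu_P:\ y\in P^{6\epsilon}\}$ is bounded below by $c\,\Id$. Here $c>0$ depends only on $d,k,K$.
\end{lemma}
\begin{proof}
We treat the pieces in order of decreasing type. Let $P$ have type $s$. Consider all sets $\mathcal T$ of pieces of pairwise different types greater than $s$, whose $6\epsilon$-neighbourhoods meet $P^{6\epsilon}$. By Lemma \ref{lem_cover}(i) there are at most $C$ such sets. We have $|\mathcal T|\le d-1-s<\dim E_P^\perp$. Hence there is a unit vector $e_{\mathcal T}\in E_P^\perp$ orthogonal to $\nu_{P'}$ for all $P'\in\mathcal T$.

On the unit sphere of $E_P^\perp$, the set $\{|\langle\cdot,e_{\mathcal T}\rangle|<c_0\}$ has normalized measure at most $Cc_0$. For small $c_0$ we can thus choose $\nu_P$ outside all these sets. The pieces with $y\in P^{6\epsilon}$ have different types, so the Gram determinant of their vectors is at least $c_0^{2d}$.
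\end{proof}

\noindent Given $\M\ge1$ and an integer $\sigma\ge4/\epsilon$, define the frequencies and the sets:
$$\mu_r=\M\sigma^r,\qquad\mathcal I_{o,r}=\{t\in\R:\ \dist(\mu_rt-c_o,\Z)<\epsilon\}.$$

\begin{lemma}\label{lem_prof}
Let $n\le K$, $N\ge1$ and $\lambda=\mu_{n+N}$. With $C$ depending only on $d,N,K$:
\begin{itemize}
\item[(i)] for each label $o$ there is a smooth function $S_o$ with $|S_o(t)-t|\le1/\mu_{n+1}$ and $|S_o^{(j)}|\le C\lambda^{j-1}$ for $j=1,2,3$, such that $\supp S_o'\subset\mathcal I_{o,r}$ for $n<r\le n+N$;
\item[(ii)] there is a smooth $1/\mu_n$-periodic function $f$, with $f'^2$ of mean $1$ and $|f^{(j)}|\le C\lambda^{j-1}$ for $j=0,1,2$, such that:
$$\supp f\subset\mathcal I_{n,r}\ \mbox{ for }\ n\le r\le n+N,\qquad\supp f''\subset\mathcal I_{n,r}\ \mbox{ for }\ n\le r\le n+N+K.$$
\end{itemize}
\end{lemma}
\begin{proof}
Each component of $\mathcal I_{o,r}$ contains at least $\epsilon\sigma$ components of $\mathcal I_{o,r+1}$. Given $r_1\le r_2$, call a component of $\mathcal I_{o,r_2}$ good if it lies in $\mathcal I_{o,r}$ for all $r_1\le r\le r_2$. Each period $1/\mu_{r_1}$ contains at least $(\epsilon\sigma)^{r_2-r_1}$ good components. Place a rescaled bump on each of them and normalize. This yields a $1/\mu_{r_1}$-periodic $b\ge0$ of mean $1$, supported in all these sets, with $|b^{(j)}|\le C\mu_{r_2}^j$. Its primitive, for $r_1=n+1$ and $r_2=n+N$, proves (i).

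For (ii), take $b$ with $o=n$, $r_1=n+N+1$ and $r_2=n+N+K$. Let $h$ be a multiple of its period $1/(\sigma\lambda)$ with $\epsilon/8\le\lambda h\le\epsilon/4$. Consider the components that are good for $r_1=n$ and $r_2=n+N$. In each of them choose, periodically, an interval $[t_1,t_1+4h]$ such that $b$ vanishes near $t_1$. On its four quarters put $f''=\lambda b,-\lambda b,-\lambda b,\lambda b$, and let $f=0$ outside these intervals. Then $f'(t_1+2h)=0$ and $f'(t+2h)=-f'(t)$ on the first half, so $f$ is smooth. Since $f'(t_1+h)\ge\epsilon/8$ and $|f''|\le C\lambda$, each interval contributes at least $c/\lambda$ to $\int f'^2$. The mean of $f'^2$ is therefore bounded below, and it remains to normalize $f$.
\end{proof}

\noindent The last lemma provides the background for Theorem \ref{thm_exact}.

\begin{lemma}\label{lem_alg}
There are $k_1\le d^2/4+3d$ affine functions $t_m(x)=\langle\xi_m,x\rangle+c_m$ on $\R^d$, and $c>0$, such that:
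$$\sum_m\xi_m\otimes\xi_m=2\,\Id,\qquad S\doteq\sum_m\sin^2t_m\;\xi_m\otimes\xi_m\ge c\,\Id,$$
and such that, for every $x_0$, the linear map:
$$(w,\phi_1,\ldots,\phi_{k_1})\mapsto\sym\nabla w+\sum_m\sin t_m(x_0)\,\phi_m\,\xi_m\otimes\xi_m$$
has a right inverse of norm at most $1/c$. Here $w$ is a homogeneous cubic vector field, the $\phi_m$ are quadratic forms, and the target is the space of homogeneous quadratic fields with values in $\R^{d\times d}_{\rm sym}$.
\end{lemma}
\begin{proof}
\step{1}{Duality} Call a family $\{\xi_m\}$ complete if $(w,\phi)\mapsto\sym\nabla w+\sum\phi_m\xi_m\otimes\xi_m$ is onto. A functional on the target is a four-linear form $\Sigma(a,b;c,e)$, symmetric in each pair, which gives the value on the field $\langle c,x\rangle\langle e,x\rangle\,\sym(a\otimes b)$. Suppose that it annihilates the range. Testing with $w=\langle b,x\rangle^3a$ gives $\Sigma(a,b;b,b)=0$. Differentiating this in $b$, in the direction $a$, gives $\Sigma(a,a;b,b)=-2\Sigma(a,b;a,b)$. Thus $\Sigma$ is symmetric under the exchange of the two pairs. Also $\Sigma(\xi_m,\xi_m;\cdot,\cdot)=0$.

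Hence $\Sigma=\sum\gamma_{st}\,q_s\otimes q_t$, where $\gamma$ is symmetric and $\{q_s\}$ is a basis of the quadratic forms vanishing at all $\xi_m$. Moreover $\sum\gamma_{st}q_s(b)q_t(b)=\Sigma(b,b;b,b)=0$. So the family is complete whenever the quartics $q_sq_t$, $s\le t$, are linearly independent.

\step{2}{A complete family} Let $d$ be even, and split $\R^d$ into planes $V_i$. In each plane take three pairwise independent vectors. For each ordered pair $i\ne j$ choose a basis $x_{ij}^1,x_{ij}^2$ of $V_i$, and for $i<j$ take the two vectors $x^s_{ij}+x^s_{ji}$. This makes $k_0=d^2/4+d$ vectors. The quadratic forms vanishing at all of them form the space $\bigoplus_{i<j}W_{ij}$. Here $W_{ij}=\mathrm{span}\{a\otimes a',b\otimes b'\}\subset V_i^*\otimes V_j^*$, where $(a,b)$ and $(a',b')$ are bases that we may prescribe freely for each pair.

It suffices to check the independence of products separately in each multidegree with respect to the planes. In multidegree $(2,2)$, the products $a^2a'^2$, $aba'b'$, $b^2b'^2$ are independent. In multidegree $(2,1,1)$, the four products have independent factors in the last two planes. In multidegree $(1,1,1,1)$ we need that, after renumbering, the sum:
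\begin{equation}\label{three}
W_{12}\otimes W_{34}\;+\;W_{13}\otimes W_{24}\;+\;W_{14}\otimes W_{23}
\end{equation}
is direct. This is a Zariski open condition on the bases. It therefore holds for generic real bases and all quadruples at once, provided that it holds for one choice of complex bases.

Let $\mathsf X,\mathsf Y,\mathsf Z$ be the Pauli matrices, that is, anticommuting involutions of $\mathbb C^2$ with $\mathsf{XYZ}=i\,\Id$. A subscript will indicate the tensor factor on which they act. Define the six spaces, in the order of (\ref{three}), as the eigenspaces:
$$\mathsf X_1\mathsf X_2=1,\quad\mathsf X_3\mathsf X_4=1,\qquad\mathsf Y_1\mathsf Y_3=1,\quad\mathsf Y_2\mathsf Y_4=1,\qquad\mathsf Z_1\mathsf Z_4=1,\quad\mathsf Z_2\mathsf Z_3=-1.$$
They have the required form. The operators $\mathsf X^{\otimes4},\mathsf Y^{\otimes4},\mathsf Z^{\otimes4}$ commute with each other and with the six operators above, and their product is $\Id$. The three summands in (\ref{three}) lie in $\{\mathsf X^{\otimes4}=1\}$, $\{\mathsf Y^{\otimes4}=1\}$ and $\{\mathsf Z^{\otimes4}=-1\}$, respectively. Hence each joint eigenspace meets at most two of the summands. Any two summands intersect trivially, because $\mathsf X_1\mathsf X_2$, $\mathsf Y_1\mathsf Y_3$ and $\mathsf Z_1\mathsf Z_4$ anticommute. So the sum is direct.

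For odd $d$, we do the above in $\R^{d-1}$ and add the vectors $e_d$ and $e_d+e_i$, $i<d$. This does not change the space of vanishing quadratic forms. In both cases $k_0\le d^2/4+2d$.

\step{3}{Redundancy} Completeness is Zariski open. There are thus $k_1=k_0+d$ integer vectors $\xi_m$, any $k_0$ of which are complete and span $\R^d$. Take the numbers $c_m/\pi$, together with $1$, linearly independent over $\mathbb Q$. As in Lemma \ref{lem_cover}, at each point at least $k_0$ of the $|\sin t_m|$ exceed a positive constant. This gives both uniform bounds. They persist under a linear change of variables, by which we arrange $\sum\xi_m\otimes\xi_m=2\,\Id$.
\end{proof}

\section{The step construction}\label{sec_step}

In this and the next section we fix $N$ as in Theorem \ref{thm_stage}, and put:
$$K=N^2,\qquad\gamma=\frac{d_*}{N},\qquad m_r=\M\sigma^{\gamma r},\qquad\mbox{so that }\;m_{r+N}=\sigma^{d_*}m_r.$$
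The integer $\sigma$ is large, and constants $C$ are independent of $\sigma$ and $\M$. For $P\in\mathcal P_r$ we write $U_P=\mu_r^{-1}P^{6\epsilon}$. A matrix field $\E$ is an \emph{error of level $r$} if:
$$\mu_r^2\|\E\|_0+\|\nabla^2\E\|_0\le Cm_r^2\log\sigma.$$
The following notion replaces the unbalanced estimates of \cite{IL}. A map $v$ is \emph{thin at level $r$ relative to $\OO'\subset\OO$} if, for every $P\in\mathcal P_r$ with $U_P\subset B_3$, there is a subspace $E\subset\R^k$ such that:
$$\dim E\le|I(P)\cap\OO'|,\qquad|\nabla^2\langle v,\nu\rangle|\le Cm_r\ \mbox{ on }U_P\ \mbox{ for all unit }\nu\perp E.$$

\begin{proposition}\label{prop_step}
Let $n\le K$, and let $v\in\C^\infty(\bar B_3,\R^k)$ be thin at level $n$ relative to $\OO$. Let $a\in\C_c^\infty(B_2)$ satisfy:
\begin{equation}\label{ass_a}
\|\nabla^ja\|_0\le Cm_{n+N}\mu_n^{j-1}\ \mbox{ for }j\le3,\qquad\|\nabla^{j+2}(a^2)\|_0\le Cm_n^2\mu_n^j\ \mbox{ for }j\le2.
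\end{equation}
Then there is a smooth $\Phi$ with $\|\nabla^2\Phi\|_0\le Cm_{n+N}\sigma^N$, which is thin relative to $\OO_n$ at every level $r\in(n,K]$, and for which:
$$Q(v+\Phi)-Q(v)\equiv a^2\eta_n\otimes\eta_n+\E'+\E''+\E^*.$$
Here $\E'$ is an error of level $n$, $\E''$ is an error of level $n+N$, and $\|\E^*\|_0\le Cm_K^2/\mu_K^2$. All supports lie within distance $C/\mu_n$ of $\supp a$.
\end{proposition}
\begin{proof}
\step{1}{Flattening} We use only those $P\in\mathcal P_n$ for which $U_P$ meets $\supp a$. Apply Lemma \ref{lem_vec} to the subspaces given by the thinness of $v$, and let $G=[\langle\nu_P,\nu_{P'}\rangle]$. Let $\ell_P$ be the affine Taylor polynomial of $\langle v,\nu_P\rangle$ at a point of $U_P$. Take cut-offs $\chi_P,\tilde\chi_P\in\C^\infty_c(U_P,[0,1])$ at scale $1/\mu_n$, with $\chi_P=1$ on $\mu_n^{-1}P^{4\epsilon}$ and $\tilde\chi_P=1$ on $\supp\chi_P$. Put $v_P=\tilde\chi_P(\langle v,\nu_P\rangle-\ell_P)$, so that $\|\nabla^jv_P\|_0\le Cm_n\mu_n^{j-2}$ for $j\le2$.

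Let $\mathcal X=\mathrm{diag}(\chi_P)$ and $\mathbb A=\Id-\mathcal X^2+\mathcal XG\mathcal X$. Locally, $\mathbb A$ differs from the identity only in a block of size at most $d$, and $\mathbb A\ge c\,\Id$ by Lemma \ref{lem_vec}. Define:
$$(\phi_P)_P=-\mathcal X\mathbb A^{-1}\mathcal X\,(v_P)_P,\qquad\phi=\sum_P\phi_P\nu_P.$$
Then $\phi_P$ obeys the same bounds as $v_P$. Where $\chi_P=1$, the $P$-th row of the linear system reads $\langle\phi,\nu_P\rangle=-v_P$. Hence:
\begin{equation}\label{affine}
\langle v+\phi,\nu_P\rangle=\ell_P\quad\mbox{on }\;\mu_n^{-1}P^{4\epsilon}.
\end{equation}
Since $\sym(\nabla\phi_P\otimes\nabla\ell_P)\equiv0$, we have:
$$Q(v+\phi)-Q(v)\equiv\sum_P\sym\big(\nabla\phi_P\otimes\nabla(2v_P+\tilde\chi_P\langle\phi,\nu_P\rangle)\big).$$
We apply Lemma \ref{lem_IBP} to each term, with $\mu=\mu_n$ and $\bar\mu=\mu_K$. The supports have bounded overlap, so the sum is equivalent to an error of level $n$ plus $\E^*$.

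\step{2}{The corrugation} Take $S_o$, $f$ and $\lambda=\mu_{n+N}$ from Lemma \ref{lem_prof}. For each type $s$, put $\Sigma_s(x)=(S_{(n,s,i)}(x_i))_{i=1}^d$. Then $\mu_n|\Sigma_s(x)-x|<\epsilon$. Take cut-offs $\psi_P\in\C_c^\infty(P^{3\epsilon})$ equal to $1$ on $P^{2\epsilon}$, and define:
$$Z=\sum_{s=0}^{d-1}Z_s,\qquad Z_s(x)=\sum_{|I(P)|=s}\psi_P(\mu_n\Sigma_s(x))\,\nu_P.$$
The coefficient of $\nu_P$ equals $1$ on $\mu_n^{-1}P^\epsilon$ and is supported in $\mu_n^{-1}P^{4\epsilon}$. By Lemma \ref{lem_vec}, $|Z|^2\ge c$ at those points of the slabs $\{h_n(\mu_nx)<\epsilon\}$ at which $a\ne0$. Let $\varpi$ be smooth and positive, with $\varpi(t)=\sqrt t$ for $t\ge c$. Define:
$$Y=\frac{aZ}{\varpi(|Z|^2)},\qquad V=f(\langle\eta_n,x\rangle)\,Y,\qquad\Phi=\phi+V.$$
Then $|Y|^2=a^2$ on the slabs, which contain the support of $f(\langle\eta_n,\cdot\rangle)$. By (\ref{ass_a}) and Lemma \ref{lem_prof}(i):
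\begin{equation}\label{Y}
\|Y\|_0\le Cm_{n+N}/\mu_n,\qquad\|\nabla^jY\|_0\le Cm_{n+N}\lambda^{j-1}\quad\mbox{for }\;j=1,2,3.
\end{equation}
This gives the claimed bound on $\nabla^2\Phi$.

\step{3}{The errors} We have $V=\sum V_P\nu_P$, with $V_P$ supported in $\mu_n^{-1}P^{4\epsilon}$. Thus (\ref{affine}) yields $\sym((\nabla V)^T\nabla(v+\phi))\equiv0$. Further:
$$Q(V)=f'^2a^2\,\eta_n\otimes\eta_n+\tfrac12\,\sym(\nabla f^2\otimes\nabla a^2)+f^2Q(Y).$$
Let $F$ be the periodic solution of $F''=f'^2-1$ with mean zero, so that $|F^{(j)}|\le C\mu_n^{j-2}$ for $j\le2$. Regard $F$, like $f$, as a function of $\langle\eta_n,x\rangle$. Then $a^2\nabla^2F\equiv F\nabla^2a^2$, and so:
$$Q(V)\equiv a^2\eta_n\otimes\eta_n+\big(F-\tfrac12f^2\big)\nabla^2a^2+f^2Q(Y).$$
We have $|(f^2)^{(j)}|\le C\lambda^{j-2}$ for $j\le2$. Hence the second term is an error of level $n$, by (\ref{ass_a}). The third is an error of level $n+N$, by (\ref{Y}).

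\step{4}{Thinness} Let $n<r\le K$ and $P\in\mathcal P_r$. Since $\|\nabla^2\phi\|_0\le Cm_r$, only $V$ matters. We use Lemma \ref{lem_cover}(ii) together with the supports in Lemma \ref{lem_prof}.

Let first $r\le n+N$. If $n\notin I(P)$, then $V=0$ on $U_P$. Assume that $n\in I(P)$. The diameter of $U_P$ is less than $\epsilon/\mu_n$, so $U_P$ meets the support of at most one summand of each $Z_s$. Hence $Z_s(U_P)$ lies in a line. If none of the labels $(n,s,i)$ belongs to $I(P)$, then $\Sigma_s$, and with it $Z_s$, is constant on the convex set $U_P$. Therefore $E=\mathrm{span}\,Z(U_P)$ has dimension at most $|I(P)\cap\OO_n|$, and $\langle V,\nu\rangle=0$ on $U_P$ for $\nu\perp E$.

Let now $r>n+N$. By (\ref{Y}), all terms of $\nabla^2V$ other than $f''Y\,\eta_n\otimes\eta_n$ are bounded by $Cm_{n+N}\le Cm_r$. If $n\notin I(P)$, then $f''=0$ on $U_P$. Otherwise, take $E=\R Y(x_P)$ for some $x_P\in U_P$. For unit $\nu\perp E$ we get $|f''\langle Y,\nu\rangle|\le C\lambda m_{n+N}/\mu_r\le Cm_r$ on $U_P$.
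\end{proof}

\section{The first stage and a proof of Theorem \ref{thm_stage}}\label{sec_stage}

\step{1}{Setting the quantities} For $n=2\ldots K$, take $\zeta_n\in\C_c^\infty(B_{1+n/(2K)})$ equal to $1$ on $B_{1+(2n-1)/(4K)}$. Put:
$$n'=\max\{1,n-d_*\},\qquad\Lambda_n=\frac{m_n}{\mu_{n'}},\qquad\mathcal R=\sum_{n=2}^K\Lambda_n^2\zeta_n^2\,\eta_n\otimes\eta_n.$$
The numbers $\Lambda_n$ do not depend on $\M$, and $\Lambda_n\le\sigma^{\gamma(d_*+1)-1}\le\sigma^{-1/2}$. Thus $\|\mathcal R\|_4\le C/\sigma\le\sigma^{-1/2}$.

\step{2}{The iteration} We apply Proposition \ref{prop_step} for $n=1\ldots K$, to the maps $v_{n-1}=v+\sum_{q<n}\Phi_q$ and to amplitudes $a_n$, starting with $a_1=a$. The sets $\OO_q$ are disjoint and $\|\nabla^2v\|_0\le m_n$. So, adding up the subspaces, we see that $v_{n-1}$ is thin at level $n$ relative to $\OO$.

Let $\E_r$ denote the sum of all errors of level $r$. These arise in the steps $r$ and $r-N$. For $n\ge2$ define:
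$$b_n=\sum_{r=n'}^{n-1}L_n(\E_r),\qquad\bar b_n=b_n*\varphi_{1/\mu_n},\qquad a_n=\zeta_n(\Lambda_n^2-\bar b_n)^{1/2}.$$
Since $m_n^2=\sigma^{2\gamma}m_{n-1}^2$, for large $\sigma$ we have $\|b_n\|_0\le\Lambda_n^2/2$ and $\|\nabla^2b_n\|_0\le m_n^2$. By induction, $\zeta_n=1$ on $\supp\bar b_n$. Consequently:
$$a_n^2=\Lambda_n^2\zeta_n^2-b_n+(b_n-\bar b_n).$$
We obtain $\|\nabla^ja_n\|_0\le C\Lambda_n\mu_n^j$, where $\Lambda_n\mu_n\le m_{n+N}$, and $\|\nabla^{j+2}a_n^2\|_0\le Cm_n^2\mu_n^j$. This is (\ref{ass_a}). The field $(b_n-\bar b_n)\eta_n\otimes\eta_n$ is an error of level $n$, and we include it in $\E_n$. There are only $K$ steps, so all constants remain independent of $\sigma$ and $\M$.

\step{3}{Summation} Let $V=\sum\Phi_n$. All supports lie in $B_{7/4}$, and:
$$Q(v+V)-Q(v)\equiv a^2e_1\otimes e_1+\mathcal R+\sum_{r=1}^{K+N}\E_r-\sum_{n=2}^Kb_n\,\eta_n\otimes\eta_n+\sum_{n=1}^K\E_n^*.$$
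For $r\le K-d_*$, the $d_*$ components of $\E_r$ are cancelled in the steps $r+1,\ldots,r+d_*$. Since $\gamma\le1/8$ and $K\ge8d_*$, the sum $E$ of the last three terms obeys:
$$\|E\|_0\le C\sigma^{-2(1-\gamma)(K-d_*)}\log\sigma\le\sigma^{-K-1}.$$
Also, $\|V\|_2\le Cm_{K+N}\sigma^N\le\tilde\M\doteq\M\sigma^{(d_*+2)N-1}$.

\step{4}{The tangential field} We have found $W_0\in\C_c^\infty(B_{7/4},\R^d)$ with $2\,\sym\nabla W_0=H+E$, where:
$$H=a^2e_1\otimes e_1+\mathcal R-Q(v+V)+Q(v),\qquad\|\nabla H\|_0\le C\tilde\M^2.$$
Put $W=W_0*\varphi_l$ with $l=\sigma^{-K-1}\tilde\M^{-2}$. Then $\|2\,\sym\nabla W-H\|_0\le C\sigma^{-K-1}$ and $\|\nabla(\sym\nabla W)\|_0\le C\tilde\M^2$. Each second derivative of $W$ is a linear combination of first derivatives of $\sym\nabla W$. Hence $\|W\|_2\le C\tilde\M^2$, which completes the proof. \qed

\section{The second stage and a proof of Theorem \ref{thm_exact}}\label{sec_exact}

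Let $T=\nabla u(0)$. We split $\R^{d+k}=E'\oplus E''$ orthogonally, with $E'=\mathrm{im}\,T\oplus\R^{k_1}$ and $k_1$ as in Lemma \ref{lem_alg}. Accordingly, we write $u=(u',u'')$, so that $Q(u)=Q(u')+Q(u'')$. The space $E''$ contains mutually orthogonal planes, identified with $\mathbb C$ and indexed by:
$$(b,c,l,\pm),\qquad\mbox{where }\;1\le b\le J,\quad0\le c\le2J,\quad1\le l\le d.$$
Let $u''_b$ be the component of $u$ in the sum of the planes with first index $b$. For a number $\bar\beta\in[\beta/2,\beta]$, to be fixed below, the background Hessian is:
$$\mathcal B=-\bar\beta\sum_m\sin t_m\;(\xi_m\otimes\xi_m)\,e_m,\qquad\mbox{where }\;e_m\in\R^{k_1}.$$
Constants $C$ do not depend on $\theta,L,\beta$. We first describe a single round of polynomial corrections.

\begin{lemma}\label{lem_Newton}
Let $\vartheta\le\theta$, $h=\vartheta^4\ell$ and $\ell'=\vartheta h$, and assume that $G\le\vartheta^6\beta^2$ and $\beta\ell\le\vartheta^8$. Let $\chi_K$ be cut-offs indexed by cubes $K$ of a grid of side $h$, with $|\nabla^j\chi_K|\le C\ell'^{-j}$. Assume that $\chi_K$ is supported in $K$, or in $2K$, and that on this set a map $u'$ and a symmetric matrix field $D$ satisfy:
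$$|\nabla u'-T|\le\theta,\quad|\nabla^2u'-\mathcal B|\le\theta\beta,\quad|\nabla^{j+2}u'|\le C\beta\ell^{-j},\quad|\nabla^jD|\le CG\ell^{2-j}.$$
Then there is $\Phi=\sum\chi_K\Phi_K$, with values in $E'$, such that for $z_K=(\nabla u')^T\Phi_K$:
\begin{gather*}
Q(u'+\Phi)-Q(u')=\sum_K\chi_KD+2\sum_K\sym(\nabla\chi_K\otimes z_K)+E,\\
|\nabla^j\Phi|\le C\frac{Gh^2}{\beta}\ell'^{-j},\qquad|\nabla^jz_K|\le CG\ell^2h^{1-j},\qquad|\nabla^jE|\le CG\vartheta^2\ell'^{2-j}.
\end{gather*}
The bounds on $E$ for $j\le3$, and all bounds on $\Phi$, use only three derivatives of $D$ and four of $u'$.
\end{lemma}
\begin{proof}
Place the origin at the centre of $K$. Let $T_K$ and $B$ be the gradient and the Hessian of $u'$ there, and let $D_2$ be the second order Taylor polynomial of $D$. We claim that there are a homogeneous quadratic $\phi$ with values in $E'\cap(\mathrm{im}\,T_K)^\perp$, and a cubic polynomial $w$ with $w(0)=0$, such that:
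$$2\,\sym\nabla w+2\,\sym((Bx)^T\nabla\phi)=D_2,\qquad|\nabla^2\phi|\le CG/\beta,\qquad|\nabla^jw|\le CG\ell^2h^{1-j}.$$
Indeed, the affine part of $D_2$ is the symmetric gradient of a quadratic polynomial. For the quadratic part, note that $\sym((Bx)^T\nabla\phi)=\sym\nabla((Bx)^T\phi)-\langle B,\phi\rangle$. After normalization by $\beta$, we thus have to invert an $O(\theta)$-perturbation of the map in Lemma \ref{lem_alg}.

Put $\Phi_K=T_K(T_K^TT_K)^{-1}w+\phi$. The bounds on $\Phi$ and on $z_K=w+(\nabla u'-T_K)^T\Phi_K$ follow directly. The field $E$ is the sum of $Q(\Phi)$ and of the following terms, multiplied by $\chi_K$:
$$D_2-D,\qquad2\,\sym\big((\nabla u'-T_K-Bx)^T\nabla\phi\big),\qquad2\,\sym\big((\nabla u'-T_K)^T\nabla(\Phi_K-\phi)\big).$$
These four quantities are bounded, up to constants, by $(Gh/(\beta\vartheta))^2$, $Gh^3/\ell$, $Gh^3/\ell$ and $\beta hG\ell^2$, respectively. Each of these numbers is at most $Gh^2\vartheta^4=G\vartheta^2\ell'^2$. Each derivative costs at most a factor $C/\ell'$.
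\end{proof}

\noindent{\bf Proof of Theorem \ref{thm_exact}.}

\step{1}{Conventions} Steps 2--4 consist of finitely many operations and use finitely many derivatives. They are performed on the whole ball, whose radius decreases by at most a constant. Throughout them, the gradient of the current map differs from $T$ by at most $C(\theta,L)\beta$. We call a field \emph{negligible} if it is bounded, with all needed derivatives, by $C(\theta,L)\beta^3$. Since $\beta$ is chosen last, such fields can be absorbed in every error term below.

Let $W$ be a vector field of size $C(\theta,L)\beta^2$. Adding $T(T^TT)^{-1}W$ to the map changes $Q$ by $2\,\sym\nabla W$ plus a negligible field, and it changes the Hessian by at most $C(\theta,L)\beta^2$. Whenever we add a field $V$ with values in $(\mathrm{im}\,T)^\perp$, we accompany it by $W=-(\nabla v)^TV$, where $v$ is the component of the current map in that space. Up to a negligible field, $Q$ then changes by:
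\begin{equation}\label{normal}
Q(V)-2\langle V,\nabla^2v\rangle.
\end{equation}
Put $R=22J$, $\ell_r=\theta^{5r+1}$ for $r\le R$, and for $r<R$:
$$h_r=\theta^4\ell_r,\qquad G_r=\theta^{58+r}\beta^2,\qquad\Lambda_r=\theta^{-25}G_r\ell_{r+1}^2.$$
Let $\zeta_r$ be an $h_r$-periodic cut-off on $\R$, at scale $\ell_{r+1}=\theta h_r$. It equals $1$ within distance $\ell_{r+1}$ of $h_r\Z$ and is supported within distance $2\ell_{r+1}$. Let $\tilde\zeta_r$ be a similar cut-off, equal to $1$ on $\supp\zeta_r$ and supported within distance $3\ell_{r+1}$. Let $\kappa_r$ be the mean of $2d\Lambda_r\zeta_r^2$, and define $\bar\beta$ by $\bar\beta^2=\beta^2-\sum_{r<R}\kappa_r$.

\step{2}{The background and the flattening} We add the field $V=\bar\beta\sum\sin t_m\,e_m$, and then $W=-\frac18\bar\beta^2\sum\sin(2t_m)\xi_m$. By Lemma \ref{lem_alg}, $Q(V)+2\,\sym\nabla W=\bar\beta^2\Id$. By (\ref{Assu}), the other term in (\ref{normal}) is $O(\theta^{60}\beta^2)$.

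Next, for each $b$ consider the unit grid shifted by $(b/J,\ldots,b/J)$. On each of its cubes take a cut-off $\chi$, equal to $1$ at distance at least $\theta$ from the boundary, and an affine Taylor polynomial $P$ of $u''_b$. Add $\chi(P-u''_b)$. By (\ref{normal}), this changes $Q$ by $O(\theta^{118}\beta^2)$, each derivative costing $C/\theta$. Afterwards $u''_b$ is locally affine at distance greater than $\theta$ from the faces of the $b$-th grid.

Take smooth functions $s_b$ at scale $\theta$, supported in that region and equal to $\pi/2$ at distance at least $2\theta$ from the faces. Put $\omega_b=\sin s_b\prod_{b'<b}\cos s_{b'}$. Then $\sum\omega_b^2\le1$, with equality except at points within distance $2\theta$ of all $J$ grids.

Call the resulting map $u_0$. We will construct $u_1,\ldots,u_R$ such that:
\begin{equation}\label{ind}
\begin{split}
&g-Q(u_r)=D_r+\sum_{r\le r'<R}\kappa_{r'}\Id+\sum_{r'<r}\sum_{i=1}^dU_{(r',i)},\\
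&|\nabla^jD_r|\le C\theta^{58+r}\beta^2\ell_r^{2-j},\qquad|\nabla^j(\nabla^2u_r'-\mathcal B)|\le C\theta^2\beta\ell_r^{-j},
\end{split}
\end{equation}
with fields $U_{(r',i)}$ specified below. We have just verified (\ref{ind}) for $r=0$.

\step{3}{A round with spirals} Let $r<R$. We apply Lemma \ref{lem_Newton} to $u_r'$ and $D_r$, with $\vartheta=\theta$, $\ell=\ell_r$ and $G=G_r$. For $\{\chi_K\}$ we take a product partition of unity, with $\partial_i\chi_K$ supported where $\dist(x_i,h_r\Z)\le\ell_{r+1}$. This replaces $D_r$ by $-E-2\sum_i\sym(e_i\otimes y_i)$, where:
$$y_i=\sum_K\partial_i\chi_K\,z_K,\qquad|\nabla^jy_i|\le C\theta^{-11}G_r\ell_{r+1}^{2-j},\qquad\zeta_r(x_i)=1\ \mbox{ on }\supp y_i.$$
For the wall $\iota=(r,i)$, and with $\tau=\theta^{13}$, define:
$$a_{l,\pm}=\zeta_r(x_i)\Big(\Lambda_r\mp\frac{y_i^l}{2\tau}\Big)^{1/2},\qquad\xi_{l,\pm}=e_i\pm\tau e_l.$$
Since $|y_i|/\tau\le C\theta\Lambda_r$, these amplitudes satisfy $|\nabla^ja_{l,\pm}|\le C\Lambda_r^{1/2}\ell_{r+1}^{-j}$. Moreover:
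\begin{equation}\label{Siota}
\mathcal S_\iota\doteq\sum_{l,\pm}a_{l,\pm}^2\,\xi_{l,\pm}\otimes\xi_{l,\pm}=2d\Lambda_r\zeta_r^2\,e_i\otimes e_i+2\tau^2\Lambda_r\zeta_r^2\,\Id-2\,\sym(e_i\otimes y_i).
\end{equation}
Order the walls lexicographically, and put $n_\iota(x)=\sum_{(r',i')<\iota}\tilde\zeta_{r'}(x_{i'})$. Fix $\psi\in\C_c^\infty((-1,1))$ with $\sum_{c\in\Z}\psi(\cdot-c)^2=1$. In the plane $(b,c,l,\pm)$ we add the spiral:
$$V=\frac A\lambda\exp\big(\sqrt{-1}\,\lambda\langle\xi_{l,\pm},x\rangle\big),\qquad A=\omega_b\,\psi(2n_\iota-c)\,a_{l,\pm},\qquad\lambda=\frac{1}{\tau\ell_{r+1}}.$$
If $\iota'<\iota$, then $n_\iota\ge n_{\iota'}+1$ on the support of the amplitudes of $\iota'$. Hence spirals of different walls that lie in the same plane have disjoint supports. Also, the flattened component $u''_b$ is locally affine on $\supp\omega_b$. So the second term of (\ref{normal}) vanishes, while:
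$$Q(V)=A^2\xi_{l,\pm}\otimes\xi_{l,\pm}+\lambda^{-2}\nabla A\otimes\nabla A.$$
The principal terms add up to $\mathcal S_\iota-U_\iota$, where:
$$U_\iota=\Big(1-\sum_b\omega_b^2\sum_{c=0}^{2J}\psi(2n_\iota-c)^2\Big)\mathcal S_\iota,\qquad|U_\iota|\le C\Lambda_r.$$
We finally add a field $W$ of the form $W^i(x_i)e_i$, with $W^i$ periodic, which replaces the first term on the right of (\ref{Siota}) by its mean $\kappa_re_i\otimes e_i$. The remaining errors are $E$, $2\tau^2\Lambda_r\zeta_r^2\Id$, the terms $\lambda^{-2}\nabla A\otimes\nabla A$, and negligible fields. Their derivatives of order $j$ are bounded by $C\theta G_r\ell_{r+1}^{2-j}$. This proves (\ref{ind}) at $r+1$. The spirals have $\C^2$ norm at most $C\lambda\Lambda_r^{1/2}\le\theta\beta$.

\step{4}{The exceptional set} Let $\theta_R=\theta^J$ and $h_R=\theta_R^4\ell_R$. Let $F_R$ be the union of those closed grid cubes of side $h_R$ which lie in $\{x\in\omega:\dist(x,\partial\omega)>2/\theta\}$ and are at distance at least $\ell_{r+1}$ from $\supp U_{(r,i)}$, for all $r,i$.

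Where $U_\iota\ne0$, either $n_\iota>J$ or $\sum\omega_b^2<1$. So each point of $\omega\setminus F_R$ satisfies one of the following:
\begin{itemize}
\item it is within distance $3/\theta$ of $\partial\omega$;
\item it is within distance $5\theta$ of all $J$ grids;
\item it lies in $J$ different sets $\{\dist(x_i,h_r\Z)\le5\theta h_r\}$.
\end{itemize}
In the second case, different grids account for different coordinates, because their shifts differ by at least $1/J$. In the third case, either two of the sets depend on different coordinates, or the period of one is smaller than the width of the other. Each of these two cases thus covers a fraction at most $C\theta^J$ of any unit cube. Hence $|\omega\setminus F_R|$ obeys the bound claimed for $|\omega\setminus F|$.

\step{5}{Rounds without spirals} For $r\ge R$, put:
$$\theta_r=2^{R-r}\theta^J,\qquad G_r=\theta_r^{22}\beta^2,\qquad h_r=\theta_r^4\ell_r,\qquad\ell_{r+1}=\theta_rh_r.$$
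We construct $u_r$ and sets $F_r$, which are unions of grid cubes of side $h_r$, such that $|\nabla^2u_r'-\mathcal B|\le\theta\beta$ everywhere, and such that on $F_r$:
\begin{equation}\label{ind2}
|\nabla^j(g-Q(u_r))|\le G_r\ell_r^{2-j}\ \mbox{ for }j\le3,\qquad|\nabla^{j+2}u_r'|\le\beta\ell_r^{-j}\ \mbox{ for }j=1,2.
\end{equation}
For $r=R$ this follows from (\ref{ind}). Given $u_r$, let $F_{r+1}$ arise from $F_r$ by removing, from each cube $K$, the open layer of width $\ell_{r+1}$ along its boundary. We apply Lemma \ref{lem_Newton} with $\vartheta=\theta_r$ and $D=g-Q(u_r)$, and with $\chi_K\in\C_c^\infty(K)$ equal to $1$ near $K\cap F_{r+1}$. The constants are now independent of $r$. On $F_{r+1}$ the new defect is $-E$, and $CG_r\theta_r^2\le G_{r+1}$. Also $|\nabla^{j+2}\Phi|\le C\theta_r^{20}\beta\ell_{r+1}^{-j}$. So the induction continues, and $u_r$ converges in $\C^2$ to a map $u_\infty$.

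Let $F=\bigcap F_r$. Then $|F_R\setminus F|\le C\sum\theta_rL^d\le C\theta^JL^d$. We claim that:
\begin{equation}\label{small}
|g-Q(u_\infty)|\le C\theta\beta^2\varrho^2.
\end{equation}
On $F$ the left hand side vanishes, by (\ref{ind2}). On $F_r\setminus F_{r+1}$ we have $u_\infty=u_{r+1}$, whose defect is at most $CG_r\ell_r^2/\theta_r\le C\theta_r\beta^2\ell_{r+2}^2$, while $\varrho\ge\ell_{r+2}$. Outside $F_R$ the defect is $D_R+\sum U_\iota$. There $\varrho\ge\ell_{R+1}$ and $|D_R|\le\theta\beta^2\ell_{R+1}^2$. Finally, on the support of $U_{(r,i)}$ we have $\varrho\ge\ell_{r+1}$ and $|U_{(r,i)}|\le\theta\beta^2\ell_{r+1}^2$.

\step{6}{Restoring shortness} Let $\mathcal T_0=T+\bar\beta\sum\cos t_m\,e_m\otimes\xi_m$, so that $\nabla\mathcal T_0=\mathcal B$. Regularize at scale $\varrho$ as in (\ref{flat}), and put $\mathcal T=\mathcal T_0+(\nabla u'_\infty-\mathcal T_0)^\flat$. Outside $F$:
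$$|\mathcal T-\nabla u'_\infty|\le C\theta\beta\varrho,\qquad|\nabla\mathcal T-\mathcal B|\le C\theta\beta,\qquad|\nabla^2\mathcal T|\le C\beta/\varrho.$$
Let $\Pi$ be the orthogonal projection of $E'$ along $\mathrm{im}\,\mathcal T$. For a small constant $t$, define:
$$\Psi=-t\beta(\varrho^\flat)^2\,\Pi\sum_m\sin t_m\,e_m,\qquad\hat u=u_\infty+\Psi,$$
with $\Psi=0$ on $F$. Then $|\nabla^j\Psi|\le Ct\beta\varrho^{2-j}$ for $j\le2$, so $\hat u\in\C^{1,1}$. Differentiating $\mathcal T^T\Psi=0$, we get:
$$Q(\hat u)-Q(u_\infty)=-2t\beta\bar\beta(\varrho^\flat)^2S+O\big((\theta t+t^2)\beta^2\varrho^2\big),$$
with $S\ge c\,\Id$ as in Lemma \ref{lem_alg}. Fix $t$ in terms of $d,k$, and let $\theta$ be small. By (\ref{small}), $g-Q(\hat u)$ is then comparable to $\beta^2\varrho^2\Id$, with constants depending only on $d,k$.

\step{7}{Localization} Let $\hat\Phi=\hat u-u$. Summing the increments gives $\|\hat\Phi\|_{1,1}\le C\beta$, where $C$ depends only on $d,k$. We also have $|(\nabla u)^T\hat\Phi|\le C\beta^2$. Indeed, the gradients of all intermediate maps differ by at most $C\beta$, so each increment may be tested against the map to which it was added. For the fields $V$, the bound is then ensured by the accompanying $W$. For the polynomial corrections it is the summable bound on $z_K$, and for $\Psi$ it follows from $\mathcal T^T\Psi=0$.

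Take $\chi\in\C_c^\infty(\omega,[0,1])$, equal to $1$ at distance at least $1/\theta$ from $\partial\omega$, with $|\nabla^j\chi|\le C\theta^j$. For $\tilde u=u+\chi\hat\Phi$ we find:
$$g-Q(\tilde u)=(1-\chi)(g-Q(u))+\chi(g-Q(\hat u))+\chi(1-\chi)Q(\hat\Phi)+O(\theta\beta^2).$$
The last term is present only where $0<\chi<1$, and $\varrho=1$ wherever $\chi<1$. Since $0\le Q(\hat\Phi)\le C\beta^2\Id$, the theorem follows from (\ref{Assu}) and step 6. \qed

\section{The Nash-Kuiper scheme and a proof of Theorem \ref{th_final}}\label{sec_NK}

We now work on $X$, with covariant derivatives, and write $\D(u)=g-u^*e$. We set:
$$J=\lfloor62p\rfloor+1.$$
The codimension in Theorem \ref{th_final} is then large enough for Theorem \ref{thm_exact}. Let $u\in\C^{1,1}(X,\R^{d+k})$, let $\rho\ge0$ be $1$-Lipschitz, and let $\M\ge1$. We call the triple $(u,\rho,\M)$ \emph{admissible} if:
$$|\nabla^2u|\le\M\ \mbox{ a.e.},\qquad\frac{\M^2\rho^2}{100C_*}\,g\le\D(u)\le100C_*\M^2\rho^2g.$$
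Below, $\rho$ is always small. All perturbations are supported in $\{\rho>0\}$, have bounded Hessians, and have gradients of size $O(\rho)$. They are thus of class $\C^{1,1}$ on $X$. We begin with mollification at a variable scale.

\begin{lemma}\label{lem_moll}
Let $t\in(0,1]$, $\M\ge1/t$, $\M\rho\le1$ and $|\nabla^2u|\le\M$. Assume that on each ball $B(x,\rho(x)/2)$ we have $|u^*e-(1-\delta_x)g|\le C\M^2\rho(x)^2$, for some number $\delta_x\in[0,1/2]$. Then there is $\bar u$, smooth on $\{\rho>0\}$ and equal to $u$ elsewhere, such that:
\begin{itemize}
\item[(i)] $|\nabla^j(\bar u-u)|\le C\M\rho^{2-j}$ for $j\le2$, and $|\nabla^j\bar u|\le C\M(t\rho)^{2-j}$ for $j\ge2$;
\item[(ii)] $|\nabla^j(\bar u^*e)|\le C\M^2\rho^2(t\rho)^{-j}$ for $j\ge1$;
\item[(iii)] if $ag\le u^*e\le bg$ on $B(x,\rho(x)/2)$ for numbers $a,b$, then $\bar u^*e$ satisfies the same inequalities at $x$, up to an error $Ct^{1/2}\M^2\rho^2$.
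\end{itemize}
\end{lemma}
\begin{proof}
Take the cover at scale $\rho/100$, with radii $r_i$. Let $S_i$ be the convolution with $\varphi_{tr_i}$ in normal coordinates at $x_i$, and put $\bar f=\sum\psi_i^2S_if$.

Fix $x$, let $r=\rho(x)/4$ and $\varepsilon=\M r$, and rescale the normal coordinates at $x$, and the target, by $r$. Then $g=\Id+O(r^2)$ on the unit ball. The transition maps to the relevant charts differ from Euclidean motions by $O(r^2)$, in every $\C^j$ norm. Hence $S_i$ reproduces affine maps and commutes with differentiation, up to errors whose $j$-th derivatives are $O(r^2t^{-j})$. Note that $r^2\le t^2\varepsilon^2$.

Write $u=u(0)+Ty+\varepsilon U(y)$, with $\|U\|_{1,1}\le C$. This gives (i). By assumption, $Q(u)-T^TT=O(\varepsilon^2)$, so $\|\sym\nabla(T^TU)\|_0\le C\varepsilon$. By the inequalities of Korn and Morrey, $T^TU$ is the sum of a bounded infinitesimal rigid motion and of a field $w$ with $\|w\|_{0,1/2}\le C\varepsilon$. Therefore, up to the errors above:
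$$Q(\bar u)=T^TT+2\varepsilon\,\overline{\sym\nabla w}+2\varepsilon\sum_i\sym(\nabla\psi_i^2\otimes S_iw)+\varepsilon^2Q(\bar U).$$
The $j$-th derivatives of the last three terms are at most $C\varepsilon^2t^{-j}$, which is (ii). Since $\sum\nabla\psi_i^2=0$, we may replace $S_iw$ by $S_iw-w=O(\varepsilon t^{1/2})$. Also, $Q(\bar U)-\overline{Q(U)}=O(t)$. Thus $Q(\bar u)=\overline{Q(u)}+O(\varepsilon^2t^{1/2})$, which gives (iii).
\end{proof}

\noindent The next statement is the global form of Theorem \ref{thm_stage}.

\begin{proposition}\label{prop_glob}
Let $\kappa\in(0,1)$. For every sufficiently large $\Theta$ there is $\delta_0>0$ such that the following holds. Let $(u,\rho,\M)$ be admissible, with $\M\rho\le\delta_0$ and $\M\ge1/\delta_0$, and let $0\le s\le\Theta^{-1/2}$. Then there is $u_1$, equal to $u$ on $\{\rho=0\}$, with:
$$|\nabla^j(u_1-u)|\le\Theta^\kappa\M\rho^{2-j}\ \mbox{ for }j\le2,\qquad|\D(u_1)-s\M^2(\rho^\flat)^2g|\le\frac{\M^2\rho^2}{\Theta}.$$
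\end{proposition}
\begin{proof}
\step{1}{Decomposition} We apply Lemma \ref{lem_moll} with a fixed small $t$. Then $\D(\bar u)$ is still comparable to $\M^2\rho^2g$, and $|\nabla^j\D(\bar u)|\le C\M^2\rho^{2-j}$. Take the cover at scale $\rho/100$, with radii $r_i$, and put $\varepsilon_i=\M r_i$. We use normal coordinates at $x_i$, rescaling them and the target by $r_i$.

By Nash's decomposition \cite{Nash1}, for every compact set of positive definite matrices there are finitely many unit vectors $\zeta_l$ and smooth functions $\gamma_l$ such that $H=\sum\gamma_l(H)^2\zeta_l\otimes\zeta_l$ on this set. For each pair $(i,l)$, rotate the coordinates so that $\zeta_l=e_1$. Let $\mathcal R_{i,l}$ be the tensor given in these coordinates by $\varepsilon_i^2\mathcal R$, with $\mathcal R$ as in Theorem \ref{thm_stage}. Put:
$$H=\D(\bar u)-s\M^2(\rho^\flat)^2g-\sum_{i,l}\mathcal R_{i,l},\qquad a_{i,l}=\psi_i\,\gamma_l(H/\varepsilon_i^2).$$
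For large $\sigma$ and $\Theta$, the subtracted terms are small, together with four derivatives, relative to the bounds on $\D(\bar u)$. So the compact set can be fixed in advance, and $\|a_{i,l}\|_4\le C_a$ with $C_a$ independent of $N$ and $\sigma$. We have $H=\sum\varepsilon_i^2a_{i,l}^2\,\zeta_l\otimes\zeta_l$.

\step{2}{Adding the primitive metrics} Split the pairs $(i,l)$ into $P$ classes, in each of which the balls $3\mathbb B_i$ are disjoint. The number $P$ does not depend on $N$ or $\sigma$. We treat the classes consecutively. On $3\mathbb B_i$, write the current map as:
$$u(0)+Ty+\varepsilon_i\big(Tw(y)+v(y)\big),\qquad\mbox{with }\;v\perp\mathrm{im}\,T.$$
Apply Theorem \ref{thm_stage} to $v$ and $a_{i,l}$, and add $\varepsilon_iV+\varepsilon_i^2T(T^TT)^{-1}W$. The induced metric changes by:
$$\varepsilon_i^2\big(Q(v+V)-Q(v)+2\,\sym\nabla W\big)+2\varepsilon_i^3\,\sym((\nabla w)^T\nabla W)+\varepsilon_i^4(\nabla W)^T(T^TT)^{-1}\nabla W.$$
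If $\delta_0$ is small in terms of $N,\sigma$, this equals $\varepsilon_i^2a_{i,l}^2\,\zeta_l\otimes\zeta_l+\mathcal R_{i,l}+O(\varepsilon_i^2\sigma^{-N^2})$. Each class multiplies the bound on the Hessian by at most $\sigma^{(d_*+2)N+1}$.

After all classes, the metric error is at most $C\sigma^{-N^2}\M^2\rho^2$, and $|\nabla^j(u_1-u)|\le\sigma^{P((d_*+2)N+1)+1}\M\rho^{2-j}$ for $j\le2$. It remains to fix $N$ with $P((d_*+2)N+1)+1\le\kappa(N^2-2)$, and to take $\sigma$ with $\sigma^{N^2-2}\le\Theta\le\sigma^{N^2-1}$.
\end{proof}

\noindent We now combine the two stages.

\begin{proposition}\label{prop_iter}
Let $B\ge2J+300$. For every sufficiently large integer $1/\theta$ there is $\delta_0>0$ such that the following holds. If $(u,\rho,\M)$ is admissible, with $\M\rho\le\delta_0$ and $\M\ge1/\delta_0$, then there is an admissible $(\tilde u,\tilde\rho,\tilde\M)$, with $\tilde u=u$ on $\{\rho=0\}$, such that:
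\begin{align*}
&\tilde\M=\theta^{-62}\M,\qquad\tilde\M\tilde\rho\le\theta^{B/2-61}\M\rho,\qquad|\{\tilde\rho>0\}|\le C\theta^J|\{\rho>0\}|,\\
&|\nabla^j(\tilde u-u)|\le\theta^{-1}\M\rho^{2-j}\quad\mbox{for }\;j=0,1.
\end{align*}
The constant $C$ does not depend on $\theta$.
\end{proposition}
\begin{proof}
\step{1}{Passing to a finer scale} Apply Proposition \ref{prop_glob} with $\Theta=\theta^{-B}$, $\kappa=1/(2B)$ and $s=\theta^{-120}/\Theta$. Put:
$$\M_1=\M/\theta,\qquad\rho_1=\theta^{B/2+1}\rho^\flat,\qquad\delta=\theta^{-120}\M_1^2\rho_1^2,\qquad L=\theta^{-J-1}.$$
Then $|\nabla^2u_1|\le\M_1$ and $|\D(u_1)-\delta g|\le4\M_1^2\rho_1^2$. The Lipschitz constant of $L\rho_1$ is at most $\theta^{120}$. So on each ball $B(x,3L\rho_1(x))$, the function $\delta$ oscillates by at most $C\M_1^2\rho_1^2$. Lemma \ref{lem_moll}, with $t=1$ and the scale $\rho_1$, now yields a map $\bar u_1$ satisfying:
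$$|\nabla^{j+2}\bar u_1|\le C\M_1\rho_1^{-j},\qquad|\D(\bar u_1)-\delta g|\le C\M_1^2\rho_1^2,\qquad|\nabla^{j+1}\D(\bar u_1)|\le C\M_1^2\rho_1^{1-j}.$$

\step{2}{Solving on most of the set} Take the cover at scale $L\rho_1$, and form the disjoint open sets $\omega_i=\mathbb B_i\setminus\bigcup_{i'<i}\bar{\mathbb B}_{i'}$. Use normal coordinates at $x_i$, rescaling them and the target by $\ell=\rho_1(x_i)$. If $\delta_0$ is small, the above bounds give (\ref{Assu}) on $B_{2L}$, with $\beta=\theta^{-60}\M_1\ell\le\delta_0$ and with $C_j$ independent of $\theta$.

We apply Theorem \ref{thm_exact} in each $\omega_i$. Let $\tilde u$ be the resulting map, and let $F$ be the union of the resulting compact sets. Put:
$$\tilde\rho=\theta\min\{\rho_1,\dist(\cdot,F)\}.$$
Then $|\nabla^2\tilde u|\le C\theta^{-60}\M_1\le\tilde\M$. On $\omega_i$, the number $\tilde\M\tilde\rho$ is within a factor $2$ of $\beta\varrho$. Outside the sets $\omega_i$, it equals $\delta^{1/2}$. Hence the new triple is admissible. The bounds on $\tilde\M\tilde\rho$ and on $\tilde u-u$ follow from the definitions.

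The boundary of $\omega_i$ lies in boundedly many spheres of comparable radii. The layer of width $3\ell/\theta$ along it therefore has measure at most $C|\mathbb B_i|/(\theta L)=C\theta^J|\mathbb B_i|$. Thus $|\omega_i\setminus F|\le C\theta^J|\mathbb B_i|$. We sum over $i$, using the bounded overlap.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th_final}.}

\step{1}{The initial map} Fix $B\ge2J+300$ with $(1-\alpha)(B/2-61)>62\alpha$. Since $J>62p$, we can fix $\theta$ so small that $C\theta^{J-62p}\le1/2$, where $C$ is the constant in Proposition \ref{prop_iter}. Take $\delta_0$ from that proposition. Decrease it so that $\delta_0/\theta\le1/100$ and $\underline u^*e<(1-\delta_0^2)g$.

As $k>d$, we may perturb $\underline u$ in $\C^1$ to a smooth embedding. The Nash-Kuiper theorem \cite{Nash1,Kui} states that a strictly short embedding of a closed manifold, in positive codimension, is a uniform limit of $\C^1$ isometric embeddings. We apply it to the metric $(1-\delta_0^2)g$ and smooth the result. This gives a smooth embedding $u_0$ with:
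$$\|u_0-\underline u\|_0\le\epsilon/2,\qquad\tfrac12\delta_0^2g\le\D(u_0)\le2\delta_0^2g.$$
For every large $\M_0$, the triple $(u_0,\rho_0,\M_0)$ with the constant $\rho_0=\delta_0/\M_0$ is admissible.

\step{2}{Convergence} Iterating Proposition \ref{prop_iter}, we obtain admissible triples $(u_i,\rho_i,\M_i)$ with:
$$\M_i=\theta^{-62i}\M_0,\qquad\M_i\rho_i\le\theta^{(B/2-61)i}\delta_0,\qquad|\{\rho_i>0\}|\le(C\theta^J)^i|X|.$$
The Hessian of $u_{i+1}-u_i$ vanishes almost everywhere on $\{\rho_i=0\}$. Hence:
$$\int_X|\nabla^2(u_{i+1}-u_i)|^p\le(2\M_{i+1})^p\,|\{\rho_i>0\}|\le(2\M_1)^p\,2^{-i}|X|.$$
By interpolation, $\|u_{i+1}-u_i\|_{1,\alpha}$ is bounded by a constant multiple of $\theta^{((1-\alpha)(B/2-61)-62\alpha)i}$. So $u_i$ converges in $W^{2,p}\cap\,\C^{1,\alpha}$ to a map $u$, and $\D(u)=0$.

\step{3}{Injectivity} We have $\|\nabla(u-u_0)\|_0\le1/10$ and $\|u-u_0\|_0\le\delta_0/\M_0$. By the first bound there is $r>0$, depending only on $u_0$, such that $u$ separates points at distance less than $r$. The map $u_0$ separates all other pairs of points by a definite amount. For large $\M_0$, the second bound thus makes $u$ injective, and it gives $\|u-\underline u\|_0\le\epsilon$. \qed

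\medskip

\noindent{\bf Proof of Corollary \ref{th_dim}.}
The upper bound is Theorem \ref{th_final}. It applies to the local problem as well, since every germ of a metric extends to a torus.

For the lower bound, let $u\in W^{2,2}$ solve (\ref{II}). For smooth maps, $\langle\partial_{is}u,\partial_{jt}u\rangle-\langle\partial_{it}u,\partial_{js}u\rangle$ is a linear combination of second derivatives of $Q(u)$. By density this persists in $W^{2,2}$, in the sense of distributions. The tangential part of $\nabla^2u$ is given by the Christoffel symbols, so (\ref{Gauss}) holds almost everywhere.

The left hand side of (\ref{Gauss}) is a linear function of the Gram matrix of the $d_*$ vectors $B_{ij}$, whose rank is at most $k$. For $k\le d_*$, its values therefore form a semialgebraic set of dimension at most $\binom{d_*+1}{2}-\binom{d_*-k+1}{2}$. The space of curvature tensors has dimension:
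$$\frac{d^2(d^2-1)}{12}=\binom{d_*+1}{2}-\binom{d+3}{4}.$$
Suppose that $\binom{d_*-k+1}{2}>\binom{d+3}{4}$. Then some curvature tensor lies outside the closure of that set. A metric having this curvature at a point has no $W^{2,2}$ isometric immersion in codimension $k$ near the point. Consequently we must have $d_*-k\le(d^2+3d+1)/\sqrt{12}$, which implies $d+k\ge\frac{3-\sqrt3}{6}d^2$. \qed

\end{document}
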